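\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Main}[Thm]{Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
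\newcommand{\ssc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sr}{\mathrm{sr}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Endoscopic transfer]{Endoscopic transfer over local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Langlands--Shelstad transfer conjecture for all connected reductive groups over local fields of positive characteristic. There is no restriction on the characteristic, or on the ramification of the group and of the endoscopic datum.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field, $G$ a connected reductive group over $F$, and $\E$ an endoscopic datum of $G$ with endoscopic group $H$. According to Langlands \cite{La2}, invariant harmonic analysis on $G(F)$ should be assembled from stable harmonic analysis on the groups $H(F)$. For packets of cuspidal Deligne--Lusztig representations, Kazhdan and Varshavsky \cite{KV} decomposed the span of the characters into $\E$-stable distributions. This notion is formulated on $G$ alone. What ties it to $H$ is the transfer conjecture of Langlands and Shelstad \cite{LS}: the $\ka$-orbital integrals of any test function on $G(F)$, multiplied by the transfer factor, should be the stable orbital integrals of a test function on $H(F)$. One needs this conjecture to define the lift of a stable distribution, and to stabilize the trace formula.

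In characteristic zero the conjecture is a theorem of Waldspurger \cite{Wa} and Ng\^o \cite{Ng}. In characteristic $p$ it has been proved for special groups, such as the inner forms of $GL_n$ (\cite{Ba}), and Gordon and Hales \cite{GH} deduced transfer from characteristic zero for sufficiently large $p$ by motivic integration (compare also \cite[3.10]{LM}). Recently Bartling and Ito \cite{BI} proved the fundamental lemma for all $p$. However, Waldspurger's passage from the fundamental lemma to transfer uses semisimple descent and the exponential map. In characteristic $p$ there is no exponential map. For small $p$, moreover, the Jordan decomposition need not be rational, and there can be infinitely many classes of tori and of unipotent elements.

The goal of this paper is to prove the transfer conjecture in characteristic $p$ for all $G$, $\E$ and $p$.

The proof does not analyze orbital integrals near singular elements. For an open subgroup $U$ of the wild inertia group, let $e_U$ be the idempotent of the Bernstein center which selects the representations whose Langlands parameter is trivial on $U$. First we show that every test function has the same orbital integrals as some $e_U*f'$, where $f'$ is supported on strongly regular elements. The function $f'$ has a transfer for elementary reasons. Then we show that $e_U*f'$ has one as well. For this we observe that on automorphic forms of a fixed level, $e_U$ acts like a spherical Hecke operator at the other places, and such operators are transferred by the fundamental lemma. The global comparison is modeled on those of \cite{Wa} and \cite{Hal}, with the Galois representations of V.~Lafforgue \cite{LaV} as an additional tool.

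The first step rests on two local results: characters are locally integrable, and a bound on the ramification of the parameter bounds the level of a representation. The former is due to Harish-Chandra \cite{HC} in characteristic zero; for results in characteristic $p$ see \cite{CGH,Ts,AAGKS} and the references there. For work related to the latter see \cite{GHS,CF}. We need both results for all groups and all $p$, so we prove them in the appendices.

\vskip 4truept
\centerline{\bf Notation and Conventions.}
\vskip 4truept

From now on $F$ has characteristic $p>0$, ring of integers $\OO$, uniformizer $\varpi$ and residue field $\mathbb F_q$. The letter $k$ stands for a global function field, with adele ring $\A$. For $E=F$ or $k$ we write $\ov E$, $\Gm_E$ and $\W_E$ for a separable closure, the Galois group and the Weil group.

Reductive groups are connected. We write $G^{\der}$, $G^{\ssc}$, $G^{\ad}$ and $W_G$ for the derived group, its simply connected covering, the adjoint group and the Weyl group. Let $\chi:G\to c_G$ be the adjoint quotient, $G^{\sr}$ the strongly regular semisimple locus, and $c_G^{\sr}$ its image. For $a\in c_G^{\sr}(E)$ put $X_a:=\chi^{-1}(a)$. The centralizers of the points of $X_a$ are canonically isomorphic and define an $E$-torus $T_a$. The tori $T_a^{\ssc}$ and $T_a^{\ad}$ are defined similarly. We call $a$ {\em elliptic} if $T_a^{\ssc}$ is anisotropic.

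We denote by $\HH(G)$ the space of locally constant compactly supported functions on $G(F)$, by $\Theta_\pi$ the character of $\pi$, and by $\delta_X$ the uniform probability measure on a compact open set $X$.

\section{Formulation of the Main result}

\begin{Emp}\label{E:datum}
Assume first that $G^{\der}=G^{\ssc}$. An {\em endoscopic datum} of $G$ can then be given by a triple $\E=(H,s,\xi)$ (see \cite[Prop. 1]{La1}). Here $H$ is a quasi-split group, $s\in Z(\wh H)^{\Gm_F}$, and $\xi:{}^LH\to{}^LG$ is an $L$-embedding which identifies $\wh H$ with the connected centralizer of $\xi(s)$. The datum is {\em elliptic} if $(Z(\wh H)^{\Gm_F})^0\subset Z(\wh G)$.

Over $\ov F$, the abstract Cartan groups of $G$ and $H$ are identified with one torus $T$. We get a finite $F$-morphism
\[
\nu:c_H=T/W_H\to T/W_G=c_G,
\]
which is \'etale on $c_H^\circ:=\nu^{-1}(c_G^{\sr})$. Let $\ov s$ be the image of $s$ in $\wh T/Z(\wh G)=\wh{T^{\ssc}}$. The finite \'etale $F$-group $\Omega:=\operatorname{Stab}_{W_G}(\ov s)/W_H$ acts freely on $c_H^\circ$.
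\end{Emp}

\begin{Not}\label{N:kappa}
Let $a\in c_G^{\sr}(F)$ and $b\in\nu^{-1}(a)(\ov F)$. A lift of $b$ to $T$ identifies $T_a$ with $T$ over $\ov F$, and so carries $\ov s$ to an element $\ka_b\in\wh{T_a^{\ssc}}$, which does not depend on the lift. The map $b\mapsto\ka_b$ is Galois equivariant, and its nonempty fibers are the $\Omega$-orbits. If $b$ is rational, then $T_b=T_a$.
\end{Not}

\begin{Not}
Fix Haar measures on $G(F)$, on $H(F)$, and on each $F$-torus, compatibly with isomorphisms. They define a measure on each $X_a(F)$. For $\gm\in X_a(F)$, the usual invariant $x\mapsto\inv(\gm,x)$ identifies the set of $G^{\ssc}(F)$-orbits in $X_a(F)$ with $H^1(F,T_a^{\ssc})$. For $f\in\HH(G)$ and a Galois invariant element $\ka$ of $\wh{T_a^{\ssc}}$, put
\[
O^\ka_\gm(f):=\int_{X_a(F)}\langle\inv(\gm,x),\ka\rangle f(x)\,dx,\qquad SO_a(f):=O^1_\gm(f).
\]
This notation makes sense for every reductive group, in particular for $H$.
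\end{Not}

\begin{Def}
Let $\Delta(b,\gm)$ be the Langlands--Shelstad transfer factor (\cite{LS}; see \cite[\S6]{Di1} for characteristic $p$). It is a nowhere vanishing locally constant function of $b\in c_H^\circ(F)$ and $\gm\in X_{\nu(b)}(F)$, defined up to a constant. The expression
\[
f^\E(b):=\Delta(b,\gm)\,O_\gm^{\ka_b}(f)
\]
does not depend on $\gm$; this fixes our sign convention for $\inv$. Put $f^\E(b):=0$ if $X_{\nu(b)}(F)$ is empty. A function $f^H\in\HH(H)$ is a {\em transfer} of $f$ if
\begin{equation}\label{Q:match}
SO_b(f^H)=f^\E(b)\quad\text{for all }b\in c_H^\circ(F).
\end{equation}
\end{Def}

\begin{Emp}\label{E:zext}
For an arbitrary $G$ the definition is as follows (\cite[4.4]{LS}). Choose a $z$-extension $G_1\to G$ with kernel $Z_1$. An endoscopic datum of $G$ gives a datum $(H_1,s,\xi_1)$ of $G_1$, and $\Delta(zb,z\gm)=\mu(z)\Delta(b,\gm)$ for a character $\mu$ of $Z_1(F)$. View $f\in\HH(G)$ as a function on $G_1(F)$. A transfer of $f$ is a locally constant function on $H_1(F)$ which transforms by $\mu$, has compact support modulo $Z_1(F)$, and satisfies (\ref{Q:match}).
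\end{Emp}

\begin{Main}
Let $G$ be a reductive group over a local field $F$ of positive characteristic, and $\E$ an endoscopic datum of $G$. Then every $f\in\HH(G)$ has a transfer.
\end{Main}

As in \cite{KV}, a distribution on $G(F)$ is {\em $\E$-stable} if it vanishes on all $f$ with $f^\E=0$. A distribution on $H(F)$ is {\em stable} if it vanishes on the common kernel of the $SO_b$.

\begin{Cor}
In the situation of \ref{E:datum}, every stable distribution $\Theta$ on $H(F)$ has a well defined lift $f\mapsto\Theta(f^H)$ to $G(F)$. These lifts are precisely the $\E$-stable distributions.
\end{Cor}
\begin{proof}
By the Main Theorem, the space of all $f^\E$ is a subspace of the space of stable orbital integrals on $H(F)$. Pass to the duals.
\end{proof}

\begin{Rem}
a) The case $s=1$ is the transfer from $G$ to its quasi-split inner form.

b) We do not treat twisted endoscopy, and we do not identify the lifts of particular stable characters.
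\end{Rem}

\section{Basic ingredients of the argument}

\subsection{Galois cohomology}

\begin{Emp}\label{E:coh}
We use the following facts for $E=F$ or $k$.

a) $H^1(E,G^{\ssc})=1$ (\cite{BT,Ha}).

b) If $G$ is quasi-split, then $X_a(E)\ne\emptyset$ for all $a\in c_G^{\sr}(E)$ (\cite{Ko1,Ra}). Every reductive group over $F$ has an elliptic maximal torus (\cite[2.4]{DB}).

c) (Tate--Nakayama.) For a torus $T$, let $A_E(T)$ be the torsion subgroup of $X_*(T)_{\Gm_E}$. It is dual to $\pi_0(\wh T^{\Gm_E})$. We have $H^1(F,T)=A_F(T)$, and $H^2(F,T)=0$ if $T$ is anisotropic. There is an exact sequence
\[
H^1(k,T)\to\textstyle\bigoplus_wH^1(k_w,T)\to A_k(T)\to\ker^2(k,T)\to0,
\]
where $\ker^i$ denotes the group of locally trivial classes. Note that $A_{k_u}(T)\to A_k(T)$ is surjective if $T$ is anisotropic over $k_u$, or if $\Gm_{k_u}$ and $\Gm_k$ have the same image in $\operatorname{Aut}X_*(T)$.
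\end{Emp}

\begin{Lem}\label{L:points}
a) If $a\in c_G^{\sr}(F)$ is elliptic, then $X_a(F)\neq\emptyset$.

b) If $a\in c_G^{\sr}(k)$ is elliptic at some place and $X_a(k_w)\ne\emptyset$ for all $w$, then $X_a(k)\neq\emptyset$.
\end{Lem}
\begin{proof}
The stack $[X_a/G^{\ssc}]$ is a gerbe banded by $T_a^{\ssc}$. In both cases its class vanishes by \ref{E:coh} c). So some $G^{\ssc}$-torsor maps to $X_a$, and this torsor is trivial by \ref{E:coh} a).
\end{proof}

\subsection{Transfer factors and the fundamental lemma}

\begin{Emp}\label{E:tf}
We recall three formal properties of transfer factors (see \cite[\S\S3, 4, 6]{LS} and \cite[I.2, I.3]{MW2}). The local and the adelic factors in characteristic $p$ are treated in \cite[\S6]{Di1} and \cite[\S5]{Di2}.

a) The factor $\Delta$ depends on $s$ only through $\ov s$. Multiplying $\xi$ by a cocycle of the Weil group with values in $Z(\wh H)$ changes only the term $\Delta_{III_2}$, namely by the character of $H(F)$ attached to this cocycle. This character is constant on strongly regular stable classes. For a global cocycle, the product of the local characters is trivial on rational points.

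b) A datum $\E$ is an elliptic datum of a Levi subgroup $M^*$ of the quasi-split inner form of $G$. If $M^*$ corresponds to no Levi subgroup $M$ of $G$, then all $f^\E$ vanish. Otherwise $f^\E$ is a constant multiple of $(f_M)^\E$ on $c_H^\circ(F)$, where $f_M\in\HH(M)$ is the normalized constant term of $f$.

c) Let $G$ and $\E$ be defined over $k$. Call $(b,\gm)$ a {\em rational pair} if $b\in c_H^\circ(k)$ and $\gm\in X_{\nu(b)}(k)$. If a rational pair exists, then the local factors can be normalized so that for every rational pair almost all $\Delta_w(b,\gm)$ are $1$, and $\prod_w\Delta_w(b,\gm)=1$.
\end{Emp}

\begin{Emp}\label{E:out}
Each $\theta\in\Omega(F)$ defines a pinned $F$-automorphism of $H$, again denoted by $\theta$. By transport of structure, $\Delta(\theta b,\gm)$ is a transfer factor for a datum with the same $\ov s$ and the same restriction of $\xi$ to $\wh H$. By \ref{E:tf} a), therefore,
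\begin{equation}\label{Q:out}
\Delta(\theta b,\gm)=\la_\theta(b)\Delta(b,\gm),\qquad f^\E(\theta b)=\la_\theta(b)f^\E(b),
\end{equation}
where $\la_\theta$ is a nonzero constant multiple of a smooth character of $H(F)$.

In the situation of \ref{E:tf} c), we have $\prod_w\la_{\theta,w}(b)=1$ for all $\theta\in\Omega(k)$ and $b\in c_H^\circ(k)$. Indeed, this product does not depend on $b$ by a), and it equals $1$ when $b$ belongs to a rational pair.
\end{Emp}

When $G$ and $\E$ are unramified, $\xi$ induces a homomorphism $h\mapsto h^H$ of spherical Hecke algebras. We need the fundamental lemma in the following form (\cite[Thm. 7.4]{BI}).

\begin{Thm}\label{T:FL}
If $G$ and $\E$ are unramified, then for a suitable normalization of $\Delta$ the function $h^H$ is a transfer of $h$ for every spherical $h$.
\end{Thm}

\subsection{Langlands parameters}

Here $G$ is an arbitrary reductive group. We use the $L$-group $\wh G\rtimes Q$, where $Q$ is a finite Galois group through which the action on $\wh G$ factors.

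\begin{Thm}[{\cite[Thm. I.9.6, Ch. IX]{FS}, \cite[Thm. 1.1]{Sc}}]\label{T:local}
Every irreducible representation $\pi$ of $G(F)$ has a semisimple parameter $\phi_\pi:\W_F\to\wh G(\CC)\rtimes Q$, with the following properties.

a) For tori this is the usual correspondence. It is compatible with parabolic induction, twisting by characters, products, and restriction along $G^{\ssc}\to G$.

b) Let $\tau\in\W_F$, and let $r$ be an algebraic representation of $\wh G\rtimes Q$ defined over $\ZZ$. Then $\pi\mapsto\Tr r(\phi_\pi(\tau))$ is an element of the Bernstein center. For every $\ell\ne p$ and every isomorphism $\CC\cong\ov{\mathbb Q}_\ell$, this element preserves the set of $\ov\ZZ_\ell$-valued functions in $\HH(G)$.
\end{Thm}

\begin{Not}
If $\tau$ lies in the wild inertia group, then $\phi_\pi(\tau)$ has finite order. The function in b) then takes countably many values, so it is constant on Bernstein components. Hence the kernel of $\phi_\pi$ on wild inertia depends only on the component of $\pi$.

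For an open subgroup $U$ of wild inertia, we denote by $e_U=e_U^G$ the idempotent of the Bernstein center which equals $1$ on $\pi$ exactly when $\phi_\pi(U)=1$.
\end{Not}

Now let $G$ be defined over $k$. Fix an integral model of $G$, a sufficiently large finite set of places $S$, and an isomorphism $\CC\cong\ov{\mathbb Q}_\ell$. By a {\em standard representation} of $G(\A)$ we mean $I=\Ind_P^G\Pi$ (normalized induction), where $\Pi$ is a cuspidal automorphic representation of the Levi quotient of a parabolic subgroup $P\subseteq G$.

\begin{Thm}[{\cite[Thm. 12.3]{LaV}, \cite{GL}, \cite[Thm. A]{LH}}]\label{T:global}
Every standard representation $I$ unramified outside $S$ has a continuous parameter $\si_I:\W_k\to\wh G(\ov{\mathbb Q}_\ell)\rtimes Q$. Outside $S$ it is unramified and compatible with the Satake isomorphism. For each place $w$, the semisimplification of $\si_I|_{\W_{k_w}}$ is the parameter of the irreducible subquotients of $I_w$.
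\end{Thm}

The references treat cuspidal representations with central character of finite order. The general case follows by twisting and Theorem \ref{T:local} a). We normalize class field theory as in Theorem \ref{T:FL}. The other normalization changes all parameters by the Chevalley involution, and does not change $e_U$.

\subsection{Three local results}

The first result is Kazhdan's spectral density theorem \cite{Ka}. It is proved for all $G$ and $F$ in \cite{HL}.

\begin{Thm}\label{T:dens}
If $f\in\HH(G)$ satisfies $\Theta_\pi(f)=0$ for all irreducible $\pi$, then every invariant distribution vanishes on $f$.
\end{Thm}

The other two are proved in Appendices \ref{A:char} and \ref{A:fin}.

\begin{Thm}\label{T:char}
a) The character of every irreducible representation of $G(F)$ is a locally $L^1$-function.

b) Let $\omega\subset G(F)$ be compact and open. As $\pi$ runs over the irreducible representations in finitely many Bernstein components, the restrictions $\Theta_\pi|_\omega$ span a finite-dimensional space.
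\end{Thm}

\begin{Thm}\label{T:fin}
If $G^{\der}=G^{\ssc}$, then each $e_U$ is supported on finitely many Bernstein components.
\end{Thm}

\section{Proof of the Main Theorem}

\subsection{Reformulation of the problem}

\begin{Emp}\label{E:red}
In the notation of \ref{E:zext}, write $f=\int_{Z_1(F)}f_1(z\,\cdot)\,dz$ with $f_1\in\HH(G_1)$. If $f_1^H$ is a transfer of $f_1$, then $\int\mu(z)^{-1}f_1^H(z\,\cdot)\,dz$ is a transfer of $f$. So we may assume that $G^{\der}=G^{\ssc}$. Levi subgroups inherit this property, so by \ref{E:tf} b) we may assume that $\E$ is elliptic.

On an open normal subgroup of finite index in $\W_F$, the embedding $\xi$ is given by a $\W_F$-equivariant homomorphism to $Z(\wh H)$. This homomorphism has finite image on inertia. Hence it maps some element of nonzero degree into the divisible group $(Z(\wh H)^{\Gm_F})^0$, and after multiplying $\xi$ by an unramified cocycle it has finite image. By \ref{E:tf} a) we may thus assume that $\xi$ is an embedding $\wh H\rtimes Q\to\wh G\rtimes Q$, where $Q=\Gal(F'/F)$ is finite.
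\end{Emp}

\begin{Prop}\label{P:key}
Under these assumptions, $e_U*f'$ has a transfer for every $U$ and every $f'\in\HH(G)$ supported on $G^{\sr}(F)$.
\end{Prop}

\begin{Emp}
Let us deduce the Main Theorem. A function $f\in\HH(G)$ acts nontrivially on only finitely many Bernstein components, so $e_U*f=f$ for some $U$. Let $\omega$ be the support of $f$, and $\mathcal V$ the span of the $\Theta_\pi|_\omega$ with $\phi_\pi(U)=1$. By Theorems \ref{T:fin} and \ref{T:char} b), $\mathcal V$ is finite-dimensional. The complement of $G^{\sr}(F)$ has measure zero, so by Theorem \ref{T:char} a) no nonzero element of $\mathcal V$ vanishes on $\omega\cap G^{\sr}(F)$. Hence every linear form on $\mathcal V$ is the evaluation at a test function supported on $\omega\cap G^{\sr}(F)$.

In particular, there is such a function $f'$ with $\Theta_\pi(f')=\Theta_\pi(f)$ whenever $\phi_\pi(U)=1$. Then $f$ and $e_U*f'$ have the same trace in all irreducible representations. By Theorem \ref{T:dens} we get $f^\E=(e_U*f')^\E$, and Proposition \ref{P:key} applies.

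The rest of this section proves Proposition \ref{P:key}. It does not use Theorems \ref{T:char} and \ref{T:fin}.
\end{Emp}

\subsection{Local preparations}

\begin{Emp}\label{E:reg}
Let $\gm\in G^{\sr}(F)$ and $a_0=\chi(\gm)$. The map $\chi:T_{a_0}\to c_G$ is \'etale at $\gm$. Hence over a small neighborhood $\omega$ of $a_0$ the tori $T_a$ are constant, and $\chi^{-1}(\omega)\cong X_{a_0}(F)\times\omega$ equivariantly. So orbital integrals are locally constant on the strongly regular locus. Conversely, the integrals of a test function over the $G^{\ssc}(F)$-orbits above $\omega$ can be prescribed to be arbitrary locally constant compactly supported functions. The same holds for $H$. We record two consequences.

a) If $f$ is supported on $G^{\sr}(F)$, then $f^\E$ is locally constant with compact support in $c_H^\circ(F)$. Thus $f$ has a transfer $f^H$, supported above the support of $f^\E$, whose integrals over all $H^{\ssc}(F)$-orbits in one stable class are equal. We call such a transfer {\em balanced}.

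b) Let $b_0\in c_H^\circ(F)$ and $a_0=\nu(b_0)$, and assume that $X_{a_0}(F)\neq\emptyset$. Let $a\mapsto b(a)$ be the section of $\nu$ through $b_0$ over a small $\omega$. Then there is a function $f$ supported on $\chi^{-1}(\omega)$ such that $f^\E(b_0)\ne0$ and, for all $a\in\omega$ and $\gm\in X_a(F)$,
\[
O_\gm^\ka(f)=0\quad\text{unless}\quad\ka\in\ka_{b(a)}\cdot\bigl((\wh{T_a^{\ssc}})^{\Gm_F}\bigr)^0.
\]
We say that $f$ is {\em adapted to $b_0$}. It remains so after multiplication by the characteristic function of $\chi^{-1}(\omega')$, for a smaller compact open neighborhood $\omega'$ of $a_0$.
\end{Emp}

\begin{Emp}\label{E:lift}
For $\ka\in\wh{T_a^{\ssc}}$, let $\wt\ka$ be a lift of $\ka$ to $\wh{T_a^{\ad}}$. It is defined up to $Z(\wh G^{\ssc})$. Since $\wh G^{\ssc}$ is simply connected, the stabilizer in $W_G$ of a lift of $\ov s$ is generated by reflections, so it equals $W_H$.

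Now let $a$ be rational, $b$ a geometric point of $\nu^{-1}(a)$, and $\tau$ a Galois element with trivial image in $Q$. Choose a lift of $b$ to $T$. Then $\tau$ acts on this lift and on $\wh{T_a^{\ad}}$ through the same element of $W_G$, up to inversion. Therefore {\em $\tau$ fixes $b$ if and only if it fixes $\wt\ka_b$}. This holds over local and over global fields.
\end{Emp}

The next lemma and its proof are due to Kottwitz \cite[Prop. 7.5]{Ko2}.

\begin{Lem}\label{L:unr}
Let $G$ be unramified and $h$ spherical. If $O^\ka_\gm(h)\neq0$, then $\wt\ka$ is fixed by inertia.
\end{Lem}
\begin{proof}
Let $T_0\subset G^{\ssc}$ be a maximal torus of a Borel subgroup, both defined over $\OO$. Put $G_1:=(G^{\ssc}\times T_0)/Z(G^{\ssc})$ and $C:=G_1/G^{\ssc}$. The center of $G_1$ is a torus, $C$ is an unramified torus, and $G_1$ acts on $G$ through $G^{\ad}$. By Lang's theorem, each $c\in C(\OO)$ lifts to an $\OO$-point of the maximal torus of $G_1$ containing $T_0$. By the Cartan decomposition, this lift preserves $h$.

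Let $a=\chi(\gm)$, let $T_1$ be the centralizer of $\gm$ in $G_1$, and let $\partial$ be the boundary map of the sequence $1\to T_a^{\ssc}\to T_1\to C\to1$. The lift of $c$ multiplies $\inv(\gm,\cdot)$ by $\partial(c)^{\pm1}$. Hence the character $\langle\partial(\cdot),\ka\rangle$ of $C(F)$ is unramified. Since $\wh{T_a^{\ad}}$ embeds into $\wh{T_1}$, the parameter of this character is $\tau\mapsto(\tau(\wt\ka)/\wt\ka)^{\pm1}\in\wh C$. So this cocycle is trivial on inertia.
\end{proof}

\subsection{Globalization}

\begin{Lem}\label{L:glob}
There exist a Galois extension $k'/k$ of global fields with group $Q$, two places $v,u$ at each of which its completion is $F'/F$, and $k$-groups $\dot G,\dot H$ with $L$-groups $\wh G\rtimes Q$, $\wh H\rtimes Q$, such that

(i) $\dot H$ is quasi-split, and $c_{\dot H}^\circ(k)$ is dense in $c_{\dot H}^\circ(k_v)\times c_{\dot H}^\circ(k_u)$;

(ii) $\dot G_v=G$, and $\dot G$ is quasi-split outside $\{u,v\}$;

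(iii) there exists a rational pair.
\end{Lem}
\begin{proof}
By Krasner's lemma and passage to a decomposition field, there is a Galois extension $k_0'/k_0$ with group $Q$ whose completion at one place is $F'/F$. Let $k/k_0$ be a separable cubic extension in which this place splits into three places $v,u,u'$, and put $k':=kk_0'$. Let $G^*$ and $\dot H$ be the quasi-split $k$-groups with the given $L$-groups.

Let $T_0$ be a maximal torus of a Borel subgroup of $\dot H$. Write it as a quotient of an induced torus split by $k'$ by a subtorus $R$. Applying \ref{E:coh} c) with the place $u'$, we see that $H^1(k,R)$ surjects onto $H^1(k_v,R)\times H^1(k_u,R)$. Hence $T_0$ has weak approximation at $\{v,u\}$. So does $\dot H$, by the open Bruhat cell. Now (i) follows from \ref{E:coh} b).

Choose $b_1\in c_{\dot H}^\circ(k)$ which is elliptic at $v$ and $u$. As $\E$ is elliptic, so is $a_1:=\nu(b_1)$. By \ref{E:coh} b) and Lemma \ref{L:points} a), there are $\gm^*\in G^*(k)$ and $\gm\in G(F)$ above $a_1$. We can choose the inner twisting $G^*_v\to G$ so that it sends $\gm^*$ to $\gm$. It then defines a class in $H^1(k_v,T_{a_1}^{\ad})$. By \ref{E:coh} c), this class extends to a global class which is trivial outside $\{u,v\}$. Let $\dot G$ be the corresponding twist of $G^*$. Then $(b_1,\gm^*)$ is a rational pair.
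\end{proof}

\begin{Emp}\label{E:norm}
From now on we omit the dots. Thus $\E$ is a global datum, and $\Omega(k)=\Omega(k_v)$. Fix integral models, and local Haar measures which give volume one to almost all $G(\OO_w)$ and $H(\OO_w)$. Normalize the $\Delta_w$ as in \ref{E:tf} c).

For almost all $w$, Theorem \ref{T:FL} holds for $\Delta_w$ up to a constant. Evaluating at the unit element and a fixed rational pair, we see that almost all these constants are $1$. Fix a finite set of places $S_0\supset\{u,v\}$, large enough for Theorem \ref{T:global}, outside which all data are unramified and the constants are $1$.
\end{Emp}

\subsection{The geometric side}

For $f\in C_c^\infty(G(\A))$ put
\[
K_f(x,y):=\sum_{\gm\in G(k)}f(x^{-1}\gm y),\qquad J^G(f):=\int_{G^{\ssc}(k)\backslash G^{\ssc}(\A)}K_f(x,x)\,dx.
\]
We equip each $T_a(\A)$ with the Tamagawa measure, written as a product of local measures. The following form of the pre-stabilization of \cite{La2} applies to every reductive group over $k$, in particular to $H$.

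\begin{Lem}\label{L:geom}
There is a Haar measure $dx$ with the following property. If $f=\otimes f_w$ and $f_u$ is supported on strongly regular elliptic elements, then $J^G(f)$ converges absolutely, and
\[
J^G(f)=\sum_a\sum_\ka\prod_wO^\ka_{\gm_a}(f_w).
\]
Here $a$ runs over the elements of $\chi(G^{\sr}(k))$ which are elliptic at $u$, $\gm_a$ is a point of $X_a(k)$, and $\ka$ runs over $(\wh{T_a^{\ssc}})^{\Gm_k}$.
\end{Lem}
\begin{proof}
Only finitely many $a$ contribute, since $c_G(k)$ is closed and discrete in $c_G(\A)$. Fix one of them, and put $T':=T_a^{\ssc}$. By \ref{E:coh} a), the $G^{\ssc}(k)$-orbits in $X_a(k)$ are indexed by $H^1(k,T')$, and the $G^{\ssc}(\A)$-orbits in $X_a(\A)$ by $\bigoplus_wH^1(k_w,T')$. Unfolding the integral and using \ref{E:coh} c), we find that the contribution of $a$ is
\[
\vol(T'(k)\backslash T'(\A))\,\frac{|\ker^1(k,T')|}{|A_k(T')|}\sum_\ka\int_{X_a(\A)}\langle\inv(\gm_a,y),\ka\rangle f(y)\,dy.
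\]
For the Tamagawa measure on $T'(\A)$, the factor before the sum is $1$ by Ono's formula (\cite[Ch. IV]{Oe}). We have $G^{\ssc}/T'=G/T_a$, and the ratio of the Artin $L$-functions of $T_a$ and $T'$ is the $L$-function of $G/G^{\der}$. Hence $dy$ differs from the product of our local measures by a constant which does not depend on $a$. We absorb this constant into $dx$.
\end{proof}

\subsection{The spectral side}

\begin{Lem}\label{L:ker}
If $f\in C_c^\infty(G(\A))$ acts by zero on all standard representations, then $K_f=0$.
\end{Lem}
\begin{proof}
Let $P=MN$ be a parabolic subgroup, and $\varphi$ a compactly supported smooth cuspidal function on $N(\A)M(k)\backslash G(\A)$. The Mellin transforms of $\varphi$ along the center of $M$ lie in sums of standard representations. So $f$ kills $\varphi$, and hence its pseudo-Eisenstein series. These series span a dense subspace of $L^2(G(k)\backslash G(\A))$ (\cite[II.1.12]{MW1}), and $K_f$ is the kernel of the action of $f$ on this space.
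\end{proof}

\begin{Lem}\label{L:hecke}
Let $S\supset S_0$ be finite, and let $\HH^S$ be the spherical Hecke algebra of $G$ outside $S$. Let $f$ and $f^H$ be test functions on $G(\A)$ and $H(\A)$ which are unit elements outside $S$. Then there exists $h\in\HH^S$ such that
\[
K_{h*f}=K_{e^G_U*f}\quad\text{and}\quad K_{h^H*f^H}=K_{e^H_U*f^H},
\]
where the idempotents act at the place $v$.
\end{Lem}
\begin{proof}
Choose compact open subgroups under which $f$ and $f^H$ are bi-invariant. Consider the standard representations of $G(\A)$ and $H(\A)$ with nonzero vectors fixed by them. Spaces of cusp forms of given level and central character are finite-dimensional. So these representations form finitely many families $\Ind(\Pi\otimes\eta)$, where $\eta$ runs over the complex torus $Y$ of characters of $M(\A)/M(\A)^1$. On each family, $e_U$ acts by a constant, $0$ or $1$.

Each family gives a homomorphism $\HH^S\to\CC[Y]$; in the case of $H$ we compose with $h\mapsto h^H$. This homomorphism is finite. Indeed, at a place split in $k'$, the Satake parameter map $Y\to\wh T/W_G$ comes from a translate of a homomorphism $Y\to\wh T$ with finite kernel.

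Suppose that the kernels of two such homomorphisms lie in a common maximal ideal. By finiteness, the two families have members on which $\HH^S$ acts by the same character. Let $\si,\si'$ be their parameters, composed with $\xi$ in the case of $H$. Let $r$ be a faithful representation of $\wh G\rtimes Q$. By Chebotarev's theorem, $r\circ\si$ and $r\circ\si'$ have the same semisimplification. The group $U$ acts on them through finite quotients, so $\si(U)=1$ if and only if $\si'(U)=1$. Since $\xi$ is injective, Theorem \ref{T:global} shows that $e_U$ acts on the two families by the same constant.

By the Chinese remainder theorem, some $h\in\HH^S$ acts on every family as $e_U$ does. Now apply Lemma \ref{L:ker} to $G$ and to $H$.
\end{proof}

\subsection{The comparison}

\begin{Emp}\label{E:choice}
Let $f_v:=f'$ be as in Proposition \ref{P:key}, and let $f_v^H$ be a transfer of $f_v$ (see \ref{E:reg} a)). We will show that
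\[
\varphi:=\frac1{|\Omega(k)|}\sum_{\theta\in\Omega(k)}\la_{\theta,v}^{-1}\cdot\bigl((e^H_U*f_v^H)\circ\theta\bigr)
\]
is a transfer of $e_U^G*f_v$. Both sides of (\ref{Q:match}) are locally constant. So by Lemma \ref{L:glob} (i) it suffices to check it at a point $b_0\in c_H^\circ(k)$ which is elliptic at $u$. Put $a_0:=\nu(b_0)$.

Let $F''/F'$ be a finite Galois extension which splits the centralizers of all elements of the support of $f_v$. Let $\mathcal C$ be the set of continuous homomorphisms $\Gm_{k'}\to Z(\wh G^{\ssc})$ which are unramified outside $v$ and trivial on $\Gm_{F''}$. It is finite by class field theory. Choose a finite set $S\supset S_0$ such that

(i) each nontrivial element of $\mathcal C$ is nontrivial on a decomposition group above some place of $S\smallsetminus\{v\}$;

(ii) $SO_{b_0}$ takes the value $1$ on the unit element at every $w\notin S$.

For $w\notin S$, let $f_w$ and $f_w^H$ be the unit elements. For $w\in S\smallsetminus\{v\}$ we have $X_{a_0}(k_w)\neq\emptyset$, by \ref{E:coh} b) if $w\ne u$, and by Lemma \ref{L:points} a) if $w=u$. Let $f_w$ be adapted to $b_0$, and let $f_w^H$ be a balanced transfer of $f_w$. Put $f:=\otimes f_w$ and $f^H:=\otimes f_w^H$.

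The images in $c_G(\A)$ of the supports of $e_U^G*f$ and $e_U^H*f^H$ contain finitely many rational points. Cutting down $f_u$ and $f_u^H$ to a smaller neighborhood of $a_0$, we may assume that

(iii) these images contain no rational point other than $a_0$.
\end{Emp}

\begin{Cl}\label{C:comp}
For every $h\in\HH^S$ we have $J^H(h^H*f^H)=|\Omega(k)|\,J^G(h*f)$.
\end{Cl}
\begin{proof}
We may assume that $h$ is a pure tensor. Then $h^H*f^H$ is a transfer of $h*f$ at every place. Expand both sides by Lemma \ref{L:geom}.

The function $f_u^H$ is balanced and supported on elliptic elements. So only the terms with $\ka=1$ survive for $H$, and the left side is $\sum_b\prod_wSO_b((h^H*f^H)_w)$, where $b\in c_H^\circ(k)$. If the term of $b$ is nonzero, then $X_{\nu(b)}$ has points at all places, hence a rational point by Lemma \ref{L:points} b). Whenever $X_{\nu(b)}(k)\ne\emptyset$, the term of $b$ equals the term of $(\nu(b),\ka_b)$ in $J^G(h*f)$, by \ref{E:tf} c). The nonempty fibers of the map $b\mapsto(\nu(b),\ka_b)$ on rational points have $|\Omega(k)|$ elements. It remains to show that every pair $(a,\ka)$ with a nonzero term lies in the image of this map.

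As $a$ is elliptic at $u$ and $f_u$ is adapted, we have $\ka=\ka_b$ for a point $b\in\nu^{-1}(a)(\ov k)$ fixed by $\Gm_{k_u}$. Consider the homomorphism
\[
c:\Gm_{k'}\to Z(\wh G^{\ssc}),\qquad c(\tau)=\tau(\wt\ka)/\wt\ka.
\]
It is trivial on $\Gm_{F''}$, and it is unramified outside $S$ by Lemma \ref{L:unr}.

Let $w\in S\smallsetminus\{v\}$, and choose any place of $\ov k$ above it. Since $f_w$ is adapted, $\ka=\ka_{b'}z$, where $b'\in c_H^\circ(k_w)$ and $z$ lies in the identity component of $(\wh{T_a^{\ssc}})^{\Gm_{k_w}}$. The element $z$ has a $\Gm_{k_w}$-invariant lift, and $\wt\ka_{b'}$ is fixed by $\Gm_{k_w}\cap\Gm_{k'}$ by \ref{E:lift}. So $c$ is trivial on all decomposition groups above $w$.

Thus $c\in\mathcal C$, and $c=1$ by \ref{E:choice} (i). By \ref{E:lift}, $\Gm_{k'}$ fixes $b$. Since $\Gm_k=\Gm_{k'}\Gm_{k_u}$, the point $b$ is rational.
\end{proof}

\begin{Emp}
We can now finish the proof of Proposition \ref{P:key}. Applying Claim \ref{C:comp} to the element $h$ of Lemma \ref{L:hecke}, we get
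\begin{equation}\label{Q:final}
J^H(e_U^H*f^H)=|\Omega(k)|\,J^G(e_U^G*f).
\end{equation}
Expand both sides by Lemma \ref{L:geom}, and put
\[
\beta:=\prod_{w\ne v}f_w^\E(b_0)=\prod_{w\neq v}SO_{b_0}(f_w^H)\neq0.
\]

By \ref{E:choice} (iii) and the choice of $f_u$, only the pair $(a_0,\ka_{b_0})$ can contribute to $J^G$. Hence
\[
J^G(e_U^G*f)=\beta\cdot(e_U^G*f_v)^\E(b_0).
\]
Indeed, both sides vanish if $X_{a_0}(k_v)$ is empty. Otherwise $X_{a_0}(k)\ne\emptyset$ by Lemma \ref{L:points} b), and we use \ref{E:tf} c).

For the same reasons, only the points $\theta b_0$ with $\theta\in\Omega(k)$ can contribute to $J^H$. By \ref{E:out}, $\prod_{w\ne v}SO_{\theta b_0}(f_w^H)=\la_{\theta,v}(b_0)^{-1}\beta$. Therefore
\[
J^H(e_U^H*f^H)=\beta\,|\Omega(k)|\,SO_{b_0}(\varphi).
\]
So (\ref{Q:final}) says that $SO_{b_0}(\varphi)=(e_U^G*f_v)^\E(b_0)$, as required.\qed
\end{Emp}

\appendix
\section{Proof of Theorem \ref{T:char}}\label{A:char}

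On the stabilizer of a point of the building, Meyer and Solleveld \cite{MS1,MS2} write a character as a limit of Euler characteristics. We show that the limit exists in $L^1$, and then use the method of Casselman \cite{Ca}. Lemma \ref{L:van} is a quantitative form of an argument of Howe \cite{Ho}. The letters $C,c$ denote positive constants which may change from line to line.

\begin{Lem}\label{L:sub}
Let $Y$ be a smooth geometrically connected affine $F$-variety, and $B\subset Y(F)$ a compact open subset with a smooth measure. Let $\Phi$ be a compact set of nonzero elements of a finite-dimensional space of regular maps from $Y$ to a vector space. Then
\[
\vol\{y\in B:\|\varphi(y)\|\le\epsilon\}\le C\epsilon^c\quad\text{for all }\varphi\in\Phi\text{ and }\epsilon>0.
\]
\end{Lem}
\begin{proof}
By compactness we may work near a point $(\varphi_0,y_0)\in\Phi\times B$, and assume that the maps are scalar. Choose analytic coordinates $t_1,t_2,\dots$ at $y_0$ such that $\varphi_0$ has finite order $i$ along the first axis. Rescale $t_1$, then the other coordinates, and then $\varphi_0$, so that $\varphi_0\in t_1^i+\varpi\OO\langle t\rangle$. The same then holds for all $\varphi$ near $\varphi_0$. By Weierstrass preparation, for fixed $t_2,t_3,\ldots\in\OO$ the function $|\varphi|$ is the absolute value of a monic polynomial of degree $i$ in $t_1$. For $\epsilon<1$, it is at most $\epsilon$ only within distance $\epsilon^{1/i}$ of a root.
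\end{proof}

Let $D$ be the Weyl discriminant of $G$, whose nonvanishing locus consists of the regular semisimple elements. Put $d(x):=\max(0,\operatorname{val}D(x))$. We let $G$ act on $\g^*$ by the coadjoint action.

\begin{Lem}\label{L:par}
Let $P\subseteq G$ be a parabolic subgroup. Over an algebraic closure of $F$,

a) if $D(y)\ne0$, then $y-1$ is injective on $\p^\perp\subset\g^*$;

b) $D$ does not vanish identically on any coset $xP$.
\end{Lem}
\begin{proof}
a) A vector fixed by $y$ is fixed by a maximal torus, so its $G$-orbit is closed. But a cocharacter contracts $\p^\perp$ to zero.

b) Choose $y\in P$ with $D(y)\neq0$. By a), the map $G\times P\to G$, $(g,z)\mapsto gyg^{-1}z$, is smooth. Its image is open, is $P\times P$-invariant, and contains $P$. As $P$ lies in the closure of every double coset, the map is surjective.
\end{proof}

\begin{Emp}\label{E:cliff}
Embed $G$ into $GL_N$ so that a maximal split torus $A$ is diagonal. For $n\ge1$ put $K_n:=G(F)\cap(1+\varpi^nM_N(\OO))$. Let $K\subset G(F)$ be an open subgroup which is compact modulo the center. On the algebra spanned by $G(F)$ we use the norm $\sup_{g\in K}\|gXg^{-1}\|$, where $\|\cdot\|$ is the matrix norm. It induces $K$-invariant norms on $\g$ and $\g^*$. Its balls around $1$ in $G(F)$ are the groups $L_n:=\bigcap_{g\in K}gK_ng^{-1}$, and $K_{n+C}\subset L_n\subset K_n$. Let $\g_n\subset\g$ be the ball of radius $q^{-n}$.

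For large $n$ and $m=\lceil2n/3\rceil$, the map $g\mapsto g-1$ induces a $K$-equivariant isomorphism $L_m/L_n\cong\g_m/\g_n$. This is because $G(F)$ is a submanifold with tangent space $\g$ at $1$. For the same reason, the image of $L_m\cap P(F)$ is the image of $\g_m\cap\p$, for any fixed parabolic $P$.

The {\em level} of an irreducible smooth representation $\rho$ of $K$ is the least $n$ such that $L_n\subset\operatorname{Ker}\rho$. Suppose that it is large. Let $\psi$ be a character of $F$ which is trivial on $\OO$ but not on $\varpi^{-1}\OO$. By Clifford theory, the characters of $L_m$ occurring in $\rho$ form one $K$-orbit. They have the form $X\mapsto\psi(\varpi^{-n}\eta(X))$, where $\eta\in\g^*$ and $\|\eta\|=1$. An element $x\in K$ permutes the corresponding eigenspaces. Only those with
\begin{equation}\label{Q:fix}
\|x\eta-\eta\|\le q^{-\lfloor n/3\rfloor}
\end{equation}
contribute to $\Tr\rho(x)$.
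\end{Emp}

\begin{Lem}\label{L:van}
Let $B\subset K$ be a compact open subgroup of $P(F)$, where $P$ is parabolic. There is a constant $C$ such that $\Tr\rho(x)=0$ whenever $\rho^B\ne0$ and the level of $\rho$ is at least $C(1+d(x))$.
\end{Lem}
\begin{proof}
By Lemma \ref{L:par} a) and the Nullstellensatz, some power $D^j$ lies in the ideal generated by the maximal minors of $y-1:\p^\perp\to\g^*$. Hence $\|y\eta-\eta\|\ge c|D(y)|^j\|\eta\|$ for all $y\in K$ and $\eta\in\p^\perp$.

If $\rho^B\neq0$, then one of the characters in \ref{E:cliff} is represented by some $\eta\in\p^\perp$. If also $\Tr\rho(x)\ne0$, then (\ref{Q:fix}) holds for this $\eta$ and a $K$-conjugate of $x$. This bounds the level.
\end{proof}

\begin{Not}\label{N:cartan}
Let $K$ be the stabilizer of a point $o$ of the reduced building. Let $G^1\subset G(F)$ be the common kernel of the unramified characters, and put $K^1:=K\cap G^1$. Fix an irreducible representation $(\pi,V)$.

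Let $P_0\supset A$ be a minimal parabolic subgroup, with simple roots $\alpha_1,\dots,\alpha_l$. Choose cocharacters $\la_i$ of $A$ with $\langle\alpha_i,\la_i\rangle>0$ and $\langle\alpha_j,\la_i\rangle=0$ for $j\ne i$. Let $\Lambda$ be the monoid generated by the $a_i:=\la_i(\varpi^{-1})$. By the Cartan decomposition,
\[
G(F)=Z(G)(F)\,K^1\,\Xi\,\Lambda\,\Xi'
\]
with $\Xi$ finite and $\Xi'$ compact. Therefore for a large $m_0$:

(i) $V$ is the sum of the spaces $gyaV^{K_{m_0}}$ with $g\in K^1$, $y\in\Xi$, $a\in\Lambda$;

(ii) each cell of the building has the form $gya\si_0$, where $\si_0$ lies in a finite set of cells fixed by $K_{m_0}$;

(iii) $B_y:=y(K_{m_0}\cap P_0(F))y^{-1}$ lies in $K^1$ for each $y\in\Xi$.

Since $a^{-1}(K_{m_0}\cap P_0(F))a\subset K_{m_0}$, the group $B_y$ fixes $ya\si_0$ and acts trivially on $yaV^{K_{m_0}}$.
\end{Not}

\begin{Emp}
For each integer $R\ge1$, let $\Sigma_R$ be the smallest convex subcomplex of the building which contains the ball of radius $R$ around $o$. It is $K$-invariant. It lies in the ball of radius $CR$, because each half-apartment is cut out of its apartment by a horoball which is a convex subcomplex.

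Let $\mathsf U_\si$ be the groups attached to the cells $\si$ by Schneider and Stuhler \cite{SS}. We take their level so large that $\mathsf U_{x_0}\subset K_{m_0}$ for a fixed vertex $x_0$. Let $V_R$ be the sum of the spaces $V^{\mathsf U_x}$ over the vertices $x$ of $\Sigma_R$. By \cite[Thm. 2.4]{MS1}, the chain complex of $\Sigma_R$ with coefficients $V^{\mathsf U_\si}$ is a resolution of $V_R$. So the character of $K$ on $V_R$ is
\begin{equation}\label{Q:EP}
\Theta_R(x)=\sum_{\si\in\Sigma_R,\ x\si=\si}\pm\Tr(x\mid V^{\mathsf U_\si}),
\end{equation}
with signs which do not depend on $V$.
\end{Emp}

\begin{Lem}\label{L:gen}
There is a constant $C$ such that $V^{L_n}\subset V_R$ for $R\geq Cn$.
\end{Lem}
\begin{proof}
For $a=\prod a_i^{n_i}\in\Lambda$, put $a':=\prod a_i^{\min(n_i,n)}$. Then $a=a'\la(\varpi^{-1})$, where $\la=\sum_{n_i>n}(n_i-n)\la_i$. Let $P_\la\supset P_0$ be the parabolic subgroup defined by $\la$, and $N_\la^-$ the opposite unipotent radical. We have $K_{m_0}=(K_{m_0}\cap N_\la^-)(K_{m_0}\cap P_\la)$.

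Conjugation by $a'$ maps the second factor into $aK_{m_0}a^{-1}$. It maps the first factor into $K_n$. Indeed, for $g\in N_\la^-$, each nonzero matrix entry of $g-1$ has nonpositive weight for all $\la_i$, and negative weight for some $\la_i$ with $n_i>n$. So $a'K_{m_0}a'^{-1}\subset K_n\cdot aK_{m_0}a^{-1}$, and hence
\[
\delta_{K_n}aV^{K_{m_0}}\subset\delta_{K_n}a'V^{K_{m_0}}.
\]

For large $n$ the group $L_n$ is normal in $K$, and it contains $yK_{n+C}y^{-1}$ for all $y\in\Xi$. By \ref{N:cartan} (i), $V^{L_n}$ thus lies in the sum of the spaces $gyaV^{K_{m_0}}$ in which all exponents of $a$ are at most $n+C$. Such a space is fixed by $\mathsf U_{gyax_0}$, and the vertex $gyax_0$ is at distance at most $Cn$ from $o$.
\end{proof}

\begin{Prop}\label{P:comp}
Both assertions of Theorem \ref{T:char} hold on each coset $g_0K^1\subset K$.
\end{Prop}
\begin{proof}
By Lemma \ref{L:gen}, $\Theta_R\to\Theta_\pi$ as distributions on $K$. By the same lemma, each irreducible constituent of $V_{R+1}/V_R$ has level at least $cR$. By \ref{N:cartan}, it has a nonzero vector fixed by some $B_y$. So Lemma \ref{L:van} shows that for large $R$ the function $\Theta_{R+1}-\Theta_R$ is supported on the set $\{d\ge cR\}$.

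Let $G_\si$ be the stabilizer of $\si$. The traces in (\ref{Q:EP}) are uniformly bounded for $x\in g_0K^1$, because there are finitely many $G(F)$-orbits of cells and each $g_0G^1\cap G_\si$ is compact. Hence
\[
\|\Theta_{R+1}-\Theta_R\|_{L^1(g_0K^1)}\le C\sum_{\si\in\Sigma_{R+1}}\vol\{x\in g_0K^1\cap G_\si:d(x)\ge cR\}.
\]
The term of $\si$ depends only on its $K^1$-orbit, so we may take $\si=ya\si_0$. Then $g_0K^1\cap G_\si$ is a union of cosets $xB_y$. By Lemma \ref{L:par} b), we can apply Lemma \ref{L:sub} to the functions $z\mapsto D(xz)$ on $yP_0y^{-1}$, with $x\in g_0K^1$. We find that the term of $\si$ is at most $Cq^{-cR}\vol(K^1\cap G_\si)$. So each $K^1$-orbit of cells contributes at most $Cq^{-cR}$. By \ref{N:cartan} (ii), there are at most $CR^l$ orbits in $\Sigma_{R+1}$. Thus $\Theta_R$ converges in $L^1(g_0K^1)$, which proves a).

The formula $\Theta_\pi=\lim\Theta_R$ holds as soon as $V^{\mathsf U_{x_0}}\neq0$. So one system of groups $\mathsf U_\si$ serves all $\pi$ in finitely many components. By (\ref{Q:EP}), $\Theta_\pi|_{g_0K^1}$ depends linearly on the functions $\Tr(\cdot\mid V^{\mathsf U_\si})$ on the finite sets $(g_0G^1\cap G_\si)/\mathsf U_\si$, where $\si$ runs over representatives of the $G(F)$-orbits. This proves b).
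\end{proof}

\begin{Emp}
It remains to treat a neighborhood of an arbitrary $g\in G(F)$. Decompose $F^N$ according to the absolute values of the eigenvalues of $g$. Some power of $g$ is semisimple and lies in an $F$-torus of $G$. Therefore a multiple of this grading is an $F$-cocharacter of $G$. Let $M$ be its centralizer, and $N^+$ and $N^-$ the unipotent radicals contracted by $g$ and by $g^{-1}$. Then $g$ lies in $M(F)$ and is compact modulo the center of $M$.

Choose a norm on $F^N$ which splits along the decomposition, and which $g$ multiplies by a constant on each summand. Consider the small balls $J\subset G(F)$ around $1$ for the operator norm. Each has an Iwahori factorization $J^-J^0J^+$ with respect to $N^-,M,N^+$. Let $Y\subset M(F)$ be a small compact open neighborhood of $g$. For every $m\in Y$ and every $J$, we have $mJ^0m^{-1}=J^0$, $mJ^+m^{-1}\subset J^+$ and $m^{-1}J^-m\subset J^-$.

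Let $V_+$ be the space of $N^+(F)$-coinvariants of $V$. The map $V^J\to V_+^{J^0}$ is surjective by Jacquet's lemma, and it intertwines $\delta_Jm\delta_J$ with $m$. The operator $(\delta_Jm\delta_J)^n=\delta_Jm^n\delta_J$ vanishes on its kernel for large $n$. As in \cite{Ca}, we get
\begin{equation}\label{Q:cas}
\Theta_\pi(\delta_{JmJ})=\Theta_{V_+}(\delta_{mJ^0}).
\end{equation}

The conjugation map $\alpha:G(F)\times Y\to G(F)$ is a submersion. The induced map $J\times^{J^0}mJ^0\to JmJ$ is injective, because an element determines its grading. Its Jacobian is constant, equal to $[J^+:mJ^+m^{-1}]=[JmJ:J]$. So its image has full measure, and $\alpha_*(\delta_J\otimes\delta_{mJ^0})=\delta_{JmJ}$. Together with (\ref{Q:cas}) this gives
\[
\alpha^*\Theta_\pi=1\otimes\Theta_{V_+}|_Y.
\]
The representation $V_+$ has finite length. If $\pi$ lies in finitely many Bernstein components, then so does $V_+$. Hence Proposition \ref{P:comp} for $M$ proves both assertions of Theorem \ref{T:char} near $g$.\qed
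\end{Emp}

\section{Proof of Theorem \ref{T:fin}}\label{A:fin}

\begin{Emp}
We argue by induction on $\dim G$. We are free to shrink $U$.

Let $G$ be a torus, split by $F'$. A character whose parameter is trivial on $U$ is trivial on the norms of a fixed open subgroup of $G(F')$. These norms form an open subgroup, since the norm map is smooth. So the theorem holds for tori.

In general, by Theorem \ref{T:local} a) and induction, $e_U$ is supported on finitely many noncuspidal components. Suppose that $G\neq G^{\ssc}$, and let $\pi$ be cuspidal with $\phi_\pi(U)=1$. The group $Z(G)(F)G^{\ssc}(F)$ is cocompact in $G(F)$. So $\pi|_{G^{\ssc}(F)}$ is finitely generated and cuspidal, hence of finite length. By induction, its constituents lie in a finite set.

If two such representations $\pi,\pi'$ have a common constituent, then the abelian group $G(F)/G^{\ssc}(F)$ has an eigenvector in $\operatorname{Hom}_{G^{\ssc}(F)}(\pi,\pi')$. Thus $\pi'\cong\pi\otimes\eta$ for a character $\eta$ of the torus $G/G^{\ssc}$. The dual torus is $Z(\wh G)$, so $\phi_\eta(U)=1$, and we conclude by the case of tori.

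Using products, we may now assume that $G$ is simply connected and almost $F$-simple. Let $K$ be the pro-$p$ radical of an Iwahori subgroup, and give it volume one. For an irreducible representation $\rho$ of $K$, let $e_\rho:=\dim\rho\cdot\ov{\Tr\rho}\in\HH(G)$ be the corresponding idempotent.
\end{Emp}

\begin{Lem}\label{L:type}
Suppose that $e_U$ is supported on infinitely many components. Then there exist $\rho$ of arbitrarily large level such that every irreducible $\pi$ containing $\rho$ is cuspidal and satisfies $\phi_\pi(U)=1$.
\end{Lem}
\begin{proof}
Call an element of the Bernstein center {\em integral} if it has the last property in Theorem \ref{T:local} b). The projector $E_n$ onto the representations of depth at most $n$ is integral (\cite[App. A]{Da}, \cite{BKV}).

The idempotent $e_U$ is integral too. Indeed, on any finite set of components all parameters are trivial on some open normal subgroup $U'\subset U$, of index $p^j$ say. For a faithful $r$ defined over $\ZZ$, we have on these components
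\[
e_U(\pi)=\prod_{\tau\in U/U'}\det\Bigl(p^{-j}\sum_{i=1}^{p^j}r(\phi_\pi(\tau))^i\Bigr).
\]
This is a polynomial over $\ZZ[1/p]$ in the traces of the $\phi_\pi(\tau)$ on the exterior powers of $r$.

For large $n$, therefore, $e:=e_U(1-E_n)$ is a nonzero integral idempotent supported on cuspidal representations. Among the irreducible representations of $K$ which occur in some $\pi$ with $e(\pi)=1$, choose $\rho$ of minimal dimension. All these dimensions are powers of $p$, so they are all divisible by $\dim\rho$.

Let $(\pi,V)$ be such that $e(\pi)=1$. Its Euler--Poincar\'e function (\cite[III.4]{SS}) has trace $1$ on $\pi$, and trace $0$ on all other irreducible representations. Evaluating it at $1$ and using the Plancherel formula, we get the formal degree
\[
\deg\pi=\sum_\si(-1)^{\dim\si}\frac{\dim V^{\mathsf U_\si}}{[G_\si:K]}.
\]
Here $\si$ runs over the faces of the chamber fixed by $K$, and the $\mathsf U_\si$ have large level. The indices are prime to $p$, and each $V^{\mathsf U_\si}$ is a representation of $K$. So $\deg\pi/\dim\rho\in\ZZ_{(p)}$. By the Plancherel formula again,
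\[
t:=\frac{(e*e_\rho)(1)}{e_\rho(1)}=\sum_{e(\pi)=1}\frac{\deg\pi}{\dim\rho}\,\dim\operatorname{Hom}_K(\rho,\pi).
\]
The sum is finite, so $t$ is a positive element of $\ZZ_{(p)}$. It is also $\ell$-integral for all $\ell\ne p$, because $e$ is integral and $e_\rho(1)$ is a power of $p$. Thus $t$ is a positive integer.

On the other hand, $(1-e)*e_\rho$ is a self-adjoint idempotent, so the square of its $L^2$-norm is $(1-t)e_\rho(1)$. Hence $t=1$ and $e*e_\rho=e_\rho$. Every $\pi$ containing $\rho$ therefore satisfies $e(\pi)=1$. In particular it has depth greater than $n$, so the level of $\rho$ tends to infinity with $n$.
\end{proof}

\begin{Lem}\label{L:ratio}
Let $\gm\in K$ be noncentral in $G$. Then $\Tr\rho(\gm)/\dim\rho\to0$ as the level of $\rho$ tends to infinity.
\end{Lem}
\begin{proof}
By \ref{E:cliff}, the absolute value of the ratio is at most
\[
\vol\{g\in K:\|\gm g\eta-g\eta\|\le q^{-\lfloor n/3\rfloor}\},
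\]
where $n$ is the level and $\|\eta\|=1$. By Lemma \ref{L:sub}, it suffices to show that the map $g\mapsto\gm g\eta-g\eta$ is nonzero for every $\eta\ne0$.

If it is zero, then $\eta$ is fixed by all geometric conjugates of $\gm$. They generate $G$, as $G$ is almost $F$-simple. So $\eta$ is invariant under a maximal torus, and thus vanishes on the root spaces. Being invariant under the root subgroups, it also vanishes on the differentials of the coroots. Since $G$ is simply connected, these vectors span $\g$, and $\eta=0$.
\end{proof}

\begin{Emp}
Suppose that the theorem fails for $G$. Extend $G$ to a group over $k$ with $k_v=F$, by Lemma \ref{L:glob} for $s=1$. Fix a large finite set $S\supset\{u,v\}$. Fix a compact open subgroup $K^v=\prod_{w\neq v}K_w$, such that $K_w=G(\OO_w)$ outside $S$ and $K_u$ contains no nontrivial central element. Let $r$ be a faithful representation of $\wh G\rtimes Q$, of dimension $n_0$.

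Consider the cuspidal automorphic representations $\Pi$ with $\Pi^{K^v}\ne0$ and $\phi_{\Pi_v}(U)=1$. By Theorem \ref{T:global}, the representations $r\circ\si_\Pi$ are unramified outside $S$, and trivial on fixed open subgroups of the wild inertia groups at the places of $S$. Hence their irreducible constituents fall into finitely many classes up to twists by characters $z^{\deg}$ (\cite{LaL}; see \cite{EK}).

Choose places $w_0,\dots,w_{n_0}\notin S$ which split in $k'$. For each choice of the classes of the constituents, the $n_0+1$ traces of Frobenius at these places depend algebraically on at most $n_0$ twisting parameters. So they satisfy a nonzero polynomial relation which does not depend on $\Pi$. These traces are the eigenvalues of algebraically independent elements of $\HH^S$. Thus some nonzero $h_0\in\HH^S$ kills all our $\Pi$. So does $h:=h_0*h_0^*$, and $h(1)>0$.

Let $f^v$ be the tensor product of $h$ and the characteristic functions of the $K_w$ for $w\in S\smallsetminus\{v\}$. Let $\rho$ be as in Lemma \ref{L:type}. Then $e_\rho\otimes f^v$ acts by zero on all standard representations. By Lemma \ref{L:ker},
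\[
\sum_{\gm\in G(k)\cap K}f^v(\gm)\,\frac{\ov{\Tr\rho(\gm)}}{\dim\rho}=0.
\]
The set of $\gm\in G(k)\cap K$ with $f^v(\gm)\ne0$ is finite and does not depend on $\rho$. Its only central element is $1$. Letting the level of $\rho$ tend to infinity, we get from Lemma \ref{L:ratio} that $h(1)=0$, a contradiction.\qed
\end{Emp}

\end{document}
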